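\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\net}{net}
\DeclareMathOperator{\tr}{tr}

\title{Hamilton cycles in graphs with an additive spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
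Let $G$ be a $d$-regular $n$-vertex graph whose non-trivial eigenvalues have absolute value at most $\lambda$. A conjecture of Krivelevich and Sudakov, now a theorem, says that $G$ is Hamiltonian once the \emph{ratio} $d/\lambda$ exceeds a constant. We show that when $d$ is at least a small power of $n$, it is enough for the \emph{difference} $d-\lambda$ to exceed a constant. This is best possible up to the value of the constant, whereas the best previous condition required $d-\lambda$ to be larger than $d^{5/6}$. More generally, we prove that $d\ge(\log n)^C$ and $d-\lambda\ge C(\log_d n)^4$ suffice, also for directed graphs.

The proof splits most edges into expanders and joins these by a spectrally thin tree of disjoint paths. The tree is found with the solution of the Kadison--Singer problem and a topological version of Hall's theorem.
\end{abstract}

\section{Introduction}

A \emph{Hamilton cycle} is a cycle that contains every vertex of a graph. Since it is NP-complete to decide whether one exists, much of the work on the subject looks for sufficient conditions that are easy to check. The classical ones, such as Dirac's, apply only to dense graphs. For sparser graphs, some of the most useful conditions are spectral. An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices in which every eigenvalue apart from the top one has absolute value at most $\lambda$.

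Krivelevich and Sudakov~\cite{KS03} proved that such a graph is Hamiltonian when $d/\lambda$ is roughly $\log n$, and conjectured that a large constant is enough. Glock, Munh\'a Correia and Sudakov~\cite{GMS} lowered the ratio to $C(\log n)^{1/3}$, and proved the conjecture for $d\ge n^{\alpha}$. The full conjecture was then proved by Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS}.

For the basic necessary conditions for Hamiltonicity, however, the relevant parameter is the difference $d-\lambda$. If $d-\lambda\ge1$, then the graph has a perfect matching when $n$ is even~\cite{BH}, and it is even $1$-tough~\cite{CW}. This leaves a wide range of graphs, from $\lambda=d/C$ to $\lambda=d-1$, that have no obvious obstruction to a Hamilton cycle. Two recent papers enter this range. Brada\v{c} and Janzer~\cite{BJ} proved that regular graphs of polylogarithmic degree are Hamiltonian under a weak expansion condition, which in spectral terms asks for $d-\lambda\ge d^{1-c}$ with a small $c>0$. M\"uyesser~\cite{Mu} showed that $\lambda\le(1-\delta)d$ and $d\ge C\delta^{-6}(\log n)^3$ suffice, that is, $d-\lambda\ge C'd^{5/6}(\log n)^{1/2}$.

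Our first result shows that, for polynomial degree, Hamiltonicity requires a gap of the same order as a perfect matching does.

\begin{thm}\label{thm:poly}
For every $\alpha>0$ there is $C>0$ such that every $(n,d,\lambda)$-graph with $d\ge n^\alpha$ and $d-\lambda\ge C$ has a Hamilton cycle.
\end{thm}

This is optimal up to the value of $C$, since there are graphs with a cut vertex for which $d-\lambda$ is bounded below by an absolute constant (Proposition~\ref{prop:tight}).

Theorem~\ref{thm:poly} is a special case of a result that allows much smaller degrees, as well as directed graphs. Our digraphs have no loops or repeated arcs, but opposite arcs are allowed. A digraph $D$ is $d$-regular if all in-degrees and out-degrees equal $d$, and $\lambda(D)$ denotes the second largest singular value of its adjacency matrix.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every $d$-regular digraph $D$ on $n$ vertices with $d\ge 2$,
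\[
d\ge(\log n)^C\qquad\text{and}\qquad d-\lambda(D)\ge C(\log_d n)^4
\]
has a directed Hamilton cycle.
\end{thm}

Replacing each edge of an $(n,d,\lambda)$-graph by two opposite arcs gives a digraph with $\lambda(D)\le\lambda$. So Theorem~\ref{thm:main} applies to graphs, and it implies Theorem~\ref{thm:poly}. It says nothing about degrees below $(\log n)^C$, for which we refer to~\cite{DMMPS,Mu}.

\subsection{Applications and related problems}

An additive gap is not decreased by adding a regular graph, and is decreased by at most $2r$ by deleting an $r$-regular one. This gives the following.

\begin{cor}\label{cor:apps}
For every $\alpha>0$ there is $C>0$ such that the following hold whenever $d\ge n^\alpha$.
\begin{enumerate}[label=(\roman*)]
\item An $(n,d,\lambda)$-graph remains Hamiltonian after the deletion of any $r$-regular spanning subgraph with $2r\le d-\lambda-C$. In particular, it has at least $(d-\lambda-C)/4$ edge-disjoint Hamilton cycles.
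\item A $d$-regular digraph on $n$ vertices is Hamiltonian if, for some $d_0$, it has a $d_0$-regular spanning subdigraph $D_0$ with $d_0-\lambda(D_0)\ge C$.
\end{enumerate}
\end{cor}

For instance, by (ii), a bounded number of generators can certify the Hamiltonicity of a Cayley digraph of polynomial degree, regardless of what the other generators are.

\section{Outline}\label{sec:outline}

In a graph with $d-\lambda=C$, a clique of order $d$ may be attached to everything else through only $O(C)$ vertices. Random walks then need about $d/C$ steps to leave the clique. A sparse random reservoir will usually miss all the connecting vertices, while a reservoir of constant density will swallow all of them for some of the cliques. The graph may also contain dense bipartite pieces, each of which imposes an exact balance condition on a Hamilton cycle.

We work in the bipartite graph $B$ that has an out-copy and an in-copy of every vertex. We call these copies \emph{slots}. Perfect matchings of $B$ correspond to cycle factors of $D$.

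\medskip\noindent\textbf{Hubs.} We split the edges of $B$ into expanders, called \emph{hubs}, and a sparse remainder $R$. Hubs may share slots. Suppose that a cycle factor uses a typical set of slots in some hub. Then we can rematch these slots so that all the cycles passing through the hub merge into one. This follows from a Hamiltonicity result for digraphs with a much larger gap, proved in Section~\ref{sec:expanding}. We therefore need a cycle factor that is typical in every hub, has no cycle inside $R$, and connects all the hubs. A similar scheme, with vertex-disjoint pieces, was used for dense graphs by K\"uhn, Lo, Osthus and Staden~\cite{KLOS}.

\medskip\noindent\textbf{A thin tree.} To connect the hubs we prescribe vertex-disjoint paths that form a spanning tree on them. These paths extend to a cycle factor if they disturb only a small part of \emph{every} cut of $B$. This is how thin trees are used for the asymmetric travelling salesman problem~\cite{AGMOS}. A random tree would lose a logarithmic factor. We instead start from the idea of Harvey and Olver~\cite{HO}, who derived thin trees from the theorem of Marcus, Spielman and Srivastava~\cite{MSS}.

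That theorem does not directly apply, because our paths occupy vertices, and deleting a vertex has a large effect on the Laplacian. We therefore split every function on the slots into its local average and a remainder. The additive gap is exactly what makes the effect on the local average small. The remainder is controlled by degree conditions, which a random choice does ensure. In between these two choices we make the paths disjoint, using a theorem of Aharoni and Berger~\cite{AB}. This is carried out in Section~\ref{sec:tree}.

\medskip\noindent\textbf{Rounding.} In Section~\ref{sec:proof} we sparsify $R$ until it is acyclic, repair the resulting weighting of $B$ by a flow, and round it to a cycle factor.

\section{Preliminaries}

\subsection{Notation}

Logarithms are natural, $n$ is sufficiently large, and all implicit constants are absolute. For a real function $f$ on a finite set, $\|f\|$ is its Euclidean norm, $\|f\|_*=\min_{a\in\mathbb R}\|f-a\|$ and $\osc f=\max f-\min f$. For matrices, $\|\cdot\|$ is the operator norm and $\preceq$ is the semidefinite order.

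We identify a weighted bipartite graph $W$ with sides $I,J$ with a non-negative $I\times J$ matrix. We write $W(s)$ for the weighted degree of $s$, and call $W$ \emph{stochastic} if all degrees equal $1$. A stochastic graph has a perfect matching. For $U\subseteq I\cup J$, let $\partial U$ be the set of edges with exactly one end in $U$, and put
\[
\net_W(U)=W(U\cap I,J\setminus U)-W(I\setminus U,U\cap J),\qquad
\cE_W(f)=\sum_{s\in I,\,t\in J}W_{st}\,(f(s)-f(t))^2 .
\]

\subsection{Some definitions and standard tools}

\begin{defn}
A weighted bipartite graph $W$ with at most $n$ vertices on each side is a \emph{$(\phi,\delta)$-expander} if its weights are at most $\delta$, its degrees lie in $[\phi,1]$, and $\cE_W(f)\ge\phi\|f\|_*^2$ for all $f$.
\end{defn}

In a $(\phi,\delta)$-expander, the matrix with entries $W_{st}/\sqrt{W(s)W(t)}$ has second singular value at most $1-\phi$. We use Cheeger's inequality in the following form. If all degrees are at most $1$ and $W(\partial U)\ge h\min(|U|,|U^c|)$ for all $U$, then $\cE_W(f)\ge\frac{h^2}2\|f\|_*^2$.

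\begin{lem}\label{lem:flow}
Suppose that $|I|=|J|$ and that every $U\subseteq I\cup J$ satisfies
\[
\operatorname{def}(U):=|U\cap I|-|U\cap J|-\net_W(U)\le \tfrac12W(\partial U).
\]
Then there is a stochastic $W'$ with $\frac12W\le W'\le\frac32W$.
\end{lem}
\begin{proof}
We need a flow $z=W'-W$ from $I$ to $J$ with $|z_e|\le W_e/2$. Its net outflow must be $1-W(s)$ at $s\in I$ and $W(t)-1$ at $t\in J$. These quantities sum to $\operatorname{def}(U)$ over $U$, and to $0$ over $I\cup J$. So the max-flow min-cut theorem applies.
\end{proof}

The next result is the higher-rank version of the theorem of Marcus, Spielman and Srivastava~\cite{MSS}. It is due to Cohen and to Br\"and\'en.

\begin{thm}[\cite{Br}]\label{thm:mss}
Let $A_1,\dots,A_N$ be positive semidefinite matrices of trace at most $\eta$ whose sum is the identity. Then they can be split into two parts, each of whose sums has norm at most $\frac12(1+\sqrt{2\eta})^2$.
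\end{thm}

\begin{thm}[\cite{AB}]\label{thm:ab}
Let $\Gamma$ be a graph of maximum degree at most $\Delta$, where $\Delta\ge1$. If a matroid on $V(\Gamma)$ has $2\Delta$ disjoint bases, then one of its bases is an independent set of $\Gamma$.
\end{thm}

This is \cite[Theorem 4.5]{AB} applied to the independence complex of $\Gamma$. Indeed, the connectivity of this complex on a set $S$, in the normalisation of~\cite{AB}, is at least $|S|/2\Delta$ by~\cite{Me}. Also, each base meets $S$ in at least as many elements as the rank of the contraction of the matroid onto $S$.

\begin{thm}[\cite{CVZ}]\label{thm:cvz}
Suppose that a multigraph is the union of $k$ edge-disjoint spanning trees. Then it has a random spanning tree $T$ with the following property. For all numbers $a_e\in[0,\beta]$ and all $\mu\ge\frac1k\sum_ea_e$, we have $\PP(\sum_{e\in T}a_e\ge2\mu)\le e^{-\mu/3\beta}$.
\end{thm}

We also need two counting and concentration results. By Karger~\cite{Ka}, an $N$-vertex graph with minimum cut $c>0$ has $O(N^{2a/c})$ cuts of weight at most $a$. By Tropp~\cite{Tr}, symmetric $N\times N$ matrices $A_j$ and independent uniform signs $\xi_j$ satisfy
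\begin{equation}\label{eq:tropp}
\PP\Big(\big\|\textstyle\sum_j\xi_jA_j\big\|\ge u\Big)\le 2N\exp\Big(-u^2\big/\,2\big\|\textstyle\sum_jA_j^2\big\|\Big).
\end{equation}

\subsection{Two rounding lemmas}

The first lemma comes from iterating Theorem~\ref{thm:mss}, as in~\cite{HO}.

\begin{lem}\label{lem:select}
Let $A_\omega,A'_\omega$ be finitely many pairs of positive semidefinite matrices with $\tr A_\omega+\tr A'_\omega\le10^{-4}$. Suppose that there are $u_\omega\ge0$ with $\sum u_\omega A_\omega=\mathrm{Id}$ and $\sum u_\omega A'_\omega\preceq\mathrm{Id}$. Then there is a multiset $\cS$ of indices with $\sum_{\cS}A_\omega\succeq\frac12\mathrm{Id}$ and $\sum_{\cS}A'_\omega\preceq2\,\mathrm{Id}$.
\end{lem}
\begin{proof}
For a large integer $t$, start with $\lfloor2^tu_\omega\rfloor$ copies of each $\omega$. For $s=t,\dots,0$ we find a multiset for which
\[
S:=2^{-s}\sum A_\omega\succeq\alpha_s\mathrm{Id}\qquad\text{and}\qquad2^{-s}\sum A'_\omega\preceq\beta_s\mathrm{Id},
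\]
where $\alpha_t=0.9$ and $\beta_t=1$.

Suppose that we have it for some $s\ge1$, with $\alpha_s\ge1/2$ and $\beta_s\ge1$. The matrices $2^{-s}(S^{-1/2}A_\omega S^{-1/2}\oplus A'_\omega/\beta_s)$ have trace at most $2^{1-s}10^{-4}$. Add matrices of equally small trace, supported on the second block, to make the sum equal to the identity. By Theorem~\ref{thm:mss}, we can split all these matrices into two parts whose sums have norm at most $\frac12(1+\eta_s)$, where $\eta_s=0.06\cdot2^{-s/2}$. Each of the two sums is then also at least $\frac12(1-\eta_s)\mathrm{Id}$.

Keeping one part gives $\alpha_{s-1}=(1-\eta_s)\alpha_s$ and $\beta_{s-1}=(1+\eta_s)\beta_s$. Since $\sum_{s\ge1}\eta_s<0.15$, we always have $\alpha_s\ge1/2$ and $\beta_s\le2$.
\end{proof}

The second lemma is a matrix version of the dependent rounding of Gandhi, Khuller, Parthasarathy and Srinivasan~\cite{GKPS}.

\begin{lem}\label{lem:round}
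Let $y$ be a weighted bipartite graph with at most $n^2$ nodes and with integer degrees. Then there is a random non-negative integer weighting $Y$ of the edges of $y$, with the same degrees, such that the following holds. Let $v$ be a node, and let $A_e$ $(e\ni v)$ be positive semidefinite matrices of order at most $n$ with $\|A_e\|\le\beta$ and $\|\sum A_e\|\le S$. Then with probability at least $1-n^{-10}$,
\[
\Big\|\sum_{e\ni v}(Y_e-y_e)A_e\Big\|\le\sqrt{\beta S}\,\log n .
\]
\end{lem}
\begin{proof}
We may assume that $S=\|\sum A_e\|\le n^2\beta$. Let $t=\lceil2\log_2n\rceil$. By the integrality of flows, we can round every weight up or down to a multiple of $2^{-t}$ without changing the degrees. This contributes an error of at most $2^{-t}S\le\sqrt{\beta S}$.

Now do the following for $j=t,\dots,1$. The edges whose weight is an odd multiple of $2^{-j}$ form a graph with even degrees. Decompose it into cycles. Along each cycle, alternately add and subtract $2^{-j}$, choosing one of the two ways independently at random. This preserves degrees and non-negativity, and at the end all weights are integers.

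In step $j$, a cycle through $v$ contributes $\pm2^{-j}(A_e-A_{e'})$, where $e,e'$ are its edges at $v$. We have $(A_e-A_{e'})^2\preceq2\beta(A_e+A_{e'})$. So by~\eqref{eq:tropp}, the error in step $j$ exceeds $2^{-j-1}\sqrt{\beta S}\log n$ with probability at most $2n\exp(-(\log n)^2/16)$. Summing over $j$ completes the proof.
\end{proof}

\subsection{Random subsets of expanders}

Statements of the following kind appear in~\cite{FHMV,Mu}. Our version allows the two random sets to depend on each other.

Fix $\phi\le1/\log n$, $\delta\le\phi^{100}$ and $1\le c\le\phi^{-12}$. Let $W$ be a $(\phi,\delta)$-expander with sides $I,J$ and degrees $q_s=W(s)$. Using the singular value decomposition, write
\[
M:=\big(W_{st}/\sqrt{q_sq_t}\big)_{s,t}=M_0+M_1+M_2 .
\]
Here $M_0$ corresponds to the top singular value, $M_1$ to the singular values in $(\phi^{15},1-\phi]$, and $M_2$ to the rest. For $s\in I$, let $u_s$ be the vector of the $s$-th coordinates of the left singular vectors of $M_1$. Then $\sum_s u_su_s^T=\mathrm{Id}$, and
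\[
\|u_s\|^2\le\phi^{-30}\sum_tM_{st}^2\le\delta\phi^{-31}.
\]
Call $S\subseteq I$ \emph{$c$-typical} if
\begin{equation}\label{eq:typical}
\Big|\sum_{s\in S}\frac{cW_{st}}{q_sq_t}-1\Big|\le\phi^2\ \text{ for all }t\in J,
\qquad\text{and}\qquad
\Big\|\sum_{s\in S}\frac c{q_s}u_su_s^T\Big\|\le1+\phi^2 .
\end{equation}
Typical subsets of $J$ are defined symmetrically.

\begin{lem}\label{lem:sample}
In this setting the following hold.
\begin{enumerate}[label=(\alph*)]
\item Suppose that in Lemma~\ref{lem:round} a node $v$ is joined to each $s\in I$ with weight $\pi_s$, where these nodes $s$ have degree $1$. Suppose that $c\pi_s\le(1+\phi^3)q_s$ for all $s\in I$, and that $\sum_sc\pi_sW_{st}/(q_sq_t)\ge1-\phi^3$ for all $t\in J$. Then $\{s:Y_{vs}=1\}$ is $c$-typical with probability at least $1-n^{-8}$.
\item If $S\subseteq I$ and $S'\subseteq J$ are $c$-typical and $|S|=|S'|$, then there is a stochastic $(\phi/4,2c\delta/\phi^2)$-expander on $S\cup S'$ all of whose edges are edges of $W$.
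\end{enumerate}
\end{lem}
\begin{proof}
(a) Consider the two sums in~\eqref{eq:typical}, taken over all $s\in I$ with coefficients $\pi_s$. They satisfy the required bounds with $\phi^3$ in place of $\phi^2$. In both sums, each term has norm at most $\delta\phi^{-44}$, and the sum of all terms has norm at most $\phi^{-13}$. So by Lemma~\ref{lem:round}, the rounding changes each sum by at most $\phi^{20}$, except with probability $n^{-10}$.

(b) Let $M'$ be the $S\times S'$ matrix with entries $cW_{st}/(q_sq_t)$. Its degrees are $1\pm\phi^2$. It is obtained from a submatrix of $M$ by multiplying each row and each column $s$ by $\sqrt{c/q_s}$. Under this operation $M_0$ has rank one, $M_1$ gets norm at most $(1+\phi^2)(1-\phi)$ by~\eqref{eq:typical}, and $M_2$ gets norm at most $\phi^{-13}\phi^{15}$. So the second singular value of $M'$ is at most $1-\phi+2\phi^2$. The second eigenvalue of its Laplacian is therefore at least $\phi-3\phi^2$, which gives $\cE_{M'}(f)\ge\frac\phi2\|f\|_*^2$.

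In particular, $M'(\partial U)\ge\frac\phi4\min(|U|,|U^c|)$. On the other hand, $\operatorname{def}(U)=-\operatorname{def}(U^c)$ is at most $\phi^2\min(|U|,|U^c|)$. Now apply Lemma~\ref{lem:flow}.
\end{proof}

\section{Hamilton cycles in expanding matrices}\label{sec:expanding}

In this section we prove the result that will merge cycles inside a hub. It is a directed analogue of results in~\cite{BJ,Mu}, and its proof uses known ideas. We connect vertices by random walks, as in~\cite{BJ}. We cover most vertices by matchings between random layers, and close the resulting paths with switches, as in~\cite{HMMP}.

\begin{prop}\label{prop:hub}
Let $\phi\le1/\log n$ and $\delta\le\phi^{100}$. Let $X$ be a $V\times V$ matrix which, viewed as a bipartite graph, is a stochastic $(\phi,\delta)$-expander. Then the digraph $\{u\to v:X_{uv}>0\}$ has a Hamilton cycle.
\end{prop}
\begin{proof}
Put $N=|V|$, so that $\phi^{-100}\le N\le n$, and let $h=\lceil3\phi^{-2}\rceil$. Since $(1-\phi)^h\le n^{-3}$, every product of at least $h$ matrices from $\{X,X^T\}$ has all its entries in $[1/2N,2/N]$. Call $Z\subseteq V$ \emph{$\eta$-sparse} if $X(s,Z)\le\eta$ and $X(Z,s)\le\eta$ for all $s\in V$. Such a set has size at most $\eta N$.

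\medskip\noindent\emph{Bridges.} Let $g\ge3h$ and fix a pattern $Y_1,\dots,Y_g\in\{X,X^T\}$. A \emph{bridge} from $u$ to $v$ is a random sequence $u=z_0,z_1,\dots,z_g=v$, chosen with probability proportional to $\prod_jY_j(z_{j-1},z_j)$.

Consider a window $[a,a+h]\subseteq[0,g]$. By the bounds on products, the joint law of $(z_0,\dots,z_a)$ and $(z_g,\dots,z_{a+h})$ is at most $4$ times the law of two independent walks, one from $u$ and one from $v$, whose steps follow $X$ or $X^T$. Any two positions lie outside the interior of some window. Hence:
\begin{itemize}
\item The law of an inner vertex $z_j$ is at most $4$ times the law of the end of a walk of positive length from $u$ or from $v$, whose pattern depends only on $j$ and $Y_1,\dots,Y_g$. So $z_j$ equals a given vertex with probability at most $4\delta$, and lies in a given $\eta$-sparse set with probability at most $4\eta$.
\item Two inner vertices coincide with probability at most $4\delta$.
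\end{itemize}

\noindent\emph{Switches.} Given four vertices $a,a',b,b'$, we build a random \emph{switch} as follows. Put $p=2h$. Take a bridge
\[
a=x_0,\ y_0,\ x_1,\ y_1,\ \dots,\ y_{p-1},\ x_p=a
\]
with pattern $X,X^T,X,X^T,\dots$. Thus $x_j\to y_j$ and $x_j\to y_{j-1}$ are arcs, with indices modulo $p$. Then add independent bridges with pattern $X,\dots,X$ and length $3h$:
\begin{itemize}
\item from $y_j$ to $x_{j-1}$, for each $j\notin\{1,2\}$;
\item from $a'$ to $x_1$, from $y_1$ to $b$, and from $y_2$ to $b'$.
\end{itemize}
We also allow a \emph{long} switch, in which the last bridge has length $3h+1$. A switch has $O(\phi^{-4})$ vertices.

Suppose that all these vertices are distinct. The directed bridges and the arcs $x_j\to y_j$ form two disjoint paths covering the switch, one from $a$ to $b'$ and one from $a'$ to $b$. Since $p$ is even, the directed bridges and the arcs $x_j\to y_{j-1}$ also form two disjoint paths covering the switch, now from $a$ to $b$ and from $a'$ to $b'$.

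\medskip\noindent\emph{Embedding the switches.} Let $m=2\lfloor\phi^{10}N/10\rfloor$ and $c=N/m\le\phi^{-12}$. Join every vertex of $V$ to four nodes, with weights $m/N$, $m/N$, $m/N$ and $1-3m/N$, and apply Lemma~\ref{lem:round}. By Lemma~\ref{lem:sample}(a), we obtain disjoint sets $T_0,T_1,T_2$ of size $m$, each of which is $c$-typical both as a set of rows and as a set of columns. By~\eqref{eq:typical}, their union $T$ is $\phi^{10}$-sparse.

Index each of the three sets by $\mathbb Z_m$. For $j=1,\dots,m/2$ we build two switches. The first has inputs $a,a'\in T_0$ and outputs $b,b'\in T_1$, at the indices $2j-1,2j$. The second has inputs in $T_1$ and outputs in $T_2$, at the indices $2j,2j+1$. We make fewer than $m$ of these $m$ switches long, so that the number of vertices left over will be divisible by $m$.

We choose the switches one at a time. Let $Z$ be the set of vertices used so far, including $T$, and stop if $Z$ ceases to be $\phi^5$-sparse. The new vertices of a random switch are distinct and avoid $Z$ with probability $1-O(\phi^{-4}\phi^5+\phi^{-8}\delta)\ge1/2$. We choose the switch conditioned on this event.

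Without the conditioning, the vertex in a given position of a switch has law at most $16$ times that of the end of a walk of positive length from one of $a,a',b,b'$. The pattern of this walk depends only on the position and on whether the switch is long. Since $T$ is $\phi^{10}$-sparse, walks with a common pattern from distinct vertices of $T$ put total weight at most $\phi^{10}$ on any vertex. Hence, for every $v$, the conditional probabilities that the successive switches use $v$ as a new vertex add up to $O(\phi^6)$.

It follows that, for each $s$, the increments of $X(s,Z)$ have conditional expectations with sum $O(\phi^6)$. Each increment is $O(\phi^{-4}\delta)$. By the martingale form of Chernoff's bound, their sum exceeds $\phi^5/2$ with probability at most $n^{-2}$. The same holds for $X(Z,s)$. So with positive probability all the switches are built, and the final set $Z$ is $\phi^5$-sparse.

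\medskip\noindent\emph{Covering the rest.} Let $r=(N-|Z|)/m$. Join every vertex of $V\setminus Z$ to $r$ nodes with weight $1/r$ each, and apply Lemma~\ref{lem:round}. Since $1\le c/r\le1+2\phi^5$ and $Z$ is $\phi^5$-sparse, Lemma~\ref{lem:sample}(a) gives a partition of $V\setminus Z$ into sets $V_1,\dots,V_r$ of size $m$ that are $c$-typical as rows and as columns. By Lemma~\ref{lem:sample}(b), there are perfect matchings $T_2\to V_1\to\dots\to V_r\to T_0$. They form $m$ disjoint paths from $T_2$ to $T_0$ that cover $V\setminus Z$.

Finally, form a directed multigraph on the switches, with one arc for each of these paths and one for each vertex of $T_1$. All in-degrees and out-degrees equal $2$, and the arcs given by $T_1$ make it connected. So it has an Euler tour. Traversing each switch in the way prescribed by this tour gives a Hamilton cycle.
\end{proof}

\section{A thin tree of connectors}\label{sec:tree}

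In this section and the next, $D$ is a digraph on a vertex set $V$ as in Theorem~\ref{thm:main}. Put
\[
\eps=10^{-4},\qquad\theta=d^{-1/1000},\qquad\ell=\lceil10^5\log_dn\rceil,\qquad\kappa=C_0\ell^4,
\]
where $C_0$ is a large absolute constant. If the constant $C$ in the theorem is large enough, then $n$ is large, $\theta\le(\log n)^{-10}$, $\kappa\le\theta^2d$ and $d-\lambda(D)\ge\kappa$.

Let $B$ be the bipartite graph on the slots $V^+\cup V^-$ that has an edge $u^+v^-$ for every arc $u\to v$. We identify arcs with edges of $B$. Let $x$ be the weighting that gives each edge of $B$ weight $1/d$.

For a subgraph $H\subseteq B$, let $\cE_H$ be the form of $x$ restricted to $H$, and let $p_H(s)=\deg_H(s)/d$. For $s\in V(H)$, let $\nu_H(s)$ be the uniform distribution on $N_H(s)$, and let $P_Hf(s)$ be the average of $f$ over $N_H(s)$. We write $\cE=\cE_B$. The spectral assumption gives
\begin{equation}\label{eq:gap}
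\cE(f)\ge\frac\kappa d\|f\|_*^2 .
\end{equation}
Every cut of $B$ has $x$-weight at least $1/2$. This follows from regularity if one side has at most $d/2$ slots, and from~\eqref{eq:gap} otherwise.

\subsection{Hubs}

\begin{lem}\label{lem:decomp}
The edges of $B$ can be partitioned into subgraphs $H_1,\dots,H_m,R$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Each $H_i$ has minimum degree at least $\theta d$, and every $U\subseteq V(H_i)$ has at least $\theta^2d\min(|U|,|V(H_i)\setminus U|)$ edges of $H_i$ leaving it.
\item The $V\times V$ adjacency matrix of $R$ has norm at most $\rho d$, where $\rho=4\sqrt\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a maximal family of edge-disjoint non-empty subgraphs satisfying (a), and let $R$ consist of the remaining edges.

Suppose that $R$ has a subgraph with $v$ vertices and $e>2\theta dv$ edges. In it, repeatedly delete a vertex of degree less than $\theta d$, or a cut of a component with fewer edges than $\theta$ times the smaller of the two degree sums. Deleting vertices removes fewer than $e/2$ edges. Charge each deleted cut to the edge-ends on its side of smaller degree sum. Each edge-end is charged at most $\log_2(2e)$ times, so the cuts remove at most $2\theta e\log_2(2e)\le e/2$ edges. Hence some component survives. It satisfies (a), contradicting maximality.

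So $R$ is $4\theta d$-degenerate, and has an orientation with out-degrees at most $4\theta d$ and in-degrees at most $d$. The matrix of this orientation has norm at most $2\sqrt\theta\,d$, which gives (b).
\end{proof}

We call $H_1,\dots,H_m$ the \emph{hubs}, and abbreviate $p_{H_i}$, $\nu_{H_i}$ and $\deg_{H_i}$ to $p_i$, $\nu_i$ and $\deg_i$. Note that $1\le m\le n$, that every slot lies in at most $1/\theta$ hubs, and that $\rho^\ell\le n^{-40}$.

\begin{lem}\label{lem:smooth}
Let $H$ be $B$ or a hub, and let $f\colon V(H)\to\mathbb R$. Then
\[
\sum_tp_H(t)\,(f(t)-P_Hf(t))^2\le2\cE_H(f)\qquad\text{and}\qquad\cE_H(P_Hf)\le\cE_H(f).
\]
Moreover, $(\osc P_Hf)^2$ is at most $4\cE(f)/\kappa$ if $H=B$, and at most $8\cE_H(f)/(\theta^5d)$ if $H$ is a hub.
\end{lem}
\begin{proof}
The first bound is Jensen's inequality. For the second, note that $\cE_H(f)=\langle f,f-P_Hf\rangle$ in the inner product with weights $p_H$, and that $P_H$ is a self-adjoint contraction in this inner product.

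For the last claim, shift $f$ so that $\|f\|=\|f\|_*$. Then $P_Hf(t)^2\le\|f\|_*^2/\deg_H(t)$. Now use~\eqref{eq:gap} if $H=B$. If $H$ is a hub, use $\cE_H(f)\ge\frac12\theta^4\|f\|_*^2$, which follows from Cheeger's inequality.
\end{proof}

\subsection{Connectors}

A \emph{run} is a tuple $\omega=(i;v_1,\dots,v_j;i')$, where $j\ge1$, $v_1\to\dots\to v_j$ is a walk in $R$, $v_1^-\in V(H_i)$ and $v_j^+\in V(H_{i'})$. Its weight is
\[
w(\omega)=p_i(v_1^-)\,d^{-(j-1)}\,p_{i'}(v_j^+).
\]
Let $(V_t)_{t\in\mathbb Z}$ be the stationary simple random walk on $D$. Its arcs that lie in hubs cut it into runs, which are almost surely finite because $\rho<1$. The probability that $V_0$ is at a given position of a given run $\omega$ is $w(\omega)/n$.

A \emph{connector} is a run with $j\le\ell$, together with a fixed directed path from $v_1$ to $v_j$ that uses only arcs of the run. The vertices, slots and arcs of a connector are those of this path. Its \emph{anchors} are $(v_1^-,i)$ and $(v_j^+,i')$, and we say that it \emph{joins} the hubs $i$ and $i'$. Let $\Omega$ be the set of connectors. By the description in terms of the random walk,
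\begin{equation}\label{eq:weights}
\sum_{\omega\ni v}w(\omega)\le1,\qquad\sum_{\omega\ni e}w(\omega)\le\frac1d,\qquad\sum_{\omega\ni(s,i)}w(\omega)\le p_i(s)
\end{equation}
for every vertex $v$, every arc $e$ and every possible anchor $(s,i)$.

For $g\colon[m]\to\mathbb R$, put $\cH(g)=\sum_{\omega\in\Omega}w(\omega)(g(i)-g(i'))^2$. The next lemma says that the effective resistance between any two hubs is small.

\begin{lem}\label{lem:resist}
Every $g\colon[m]\to\mathbb R$ satisfies $(\osc g)^2\le50\ell\,\cH(g)/\kappa$.
\end{lem}
\begin{proof}
If the run containing time $t$ is $(i;\dots;i')$, put $G_t^-=g(i)$ and $G_t^+=g(i')$. Let $Q=n\,\EE(G_0^--G_0^+)^2$. The run containing time $0$ has more than $\ell$ vertices with probability at most $(\ell+1)\rho^\ell$. Hence
\begin{equation}\label{eq:Q}
Q\le\ell\,\cH(g)+n^{-10}(\osc g)^2 .
\end{equation}
Let $F(v)=\EE[G_0^+\mid V_0=v]$, and shift $g$ so that $F$ has mean zero. By the Markov property, $F(V_0)$ is the expectation of $G_0^+$ given the walk up to time $0$. Therefore
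\[
n\,\EE(G_0^--F(V_0))^2+n\,\EE(G_0^+-F(V_0))^2=Q .
\]
Since $G_0^+\in\{G_1^-,G_1^+\}$, stationarity gives $n\,\EE(G_0^+-F(V_1))^2\le Q$. Consequently,
\[
n\,\EE(F(V_0)-F(V_1))^2\le4Q\qquad\text{and}\qquad n\,\EE(G_0^--F(V_1))^2\le4Q .
\]
The first of these expressions equals $\cE(f)$, where $f(v^\pm)=F(v)$. So~\eqref{eq:gap} gives $\|F\|^2\le2dQ/\kappa$.

Fix a hub $i$, and let $A$ be the event that the arc $V_{-1}\to V_0$ lies in $H_i$. Since $H_i$ has at least $(\theta d)^2$ edges, $\PP(A)\ge\theta^2d/n\ge\kappa/n$. On $A$ we have $G_0^-=g(i)$, so
\[
\EE[(g(i)-F(V_1))^2\mid A]\le4Q/\kappa .
\]
Given $A$, the vertex $V_1$ takes each value with probability at most $1/d$, so $\EE[F(V_1)^2\mid A]\le2Q/\kappa$. Thus $g(i)^2\le12Q/\kappa$ for all $i$, and $(\osc g)^2\le48Q/\kappa$. Together with~\eqref{eq:Q}, this proves the lemma.
\end{proof}

To measure how much a connector disturbs the cuts of $B$, we associate with it at most $\ell+1$ probability measures on the slots, called its \emph{links}. An arc $st$ of the connector gives the link $\frac12(\nu_B(s)+\nu_B(t))$. An anchor $(s,i)$ gives the link $\frac12(\nu_B(s)+\nu_i(s))$. We write $\mu\in\omega$ if $\mu$ is a link of $\omega$.

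\begin{lem}\label{lem:links}
Every function $f$ on the slots satisfies $\sum_{\omega\in\Omega}w(\omega)\sum_{\mu\in\omega}\Var_\mu f\le5\,\cE(f)$.
\end{lem}
\begin{proof}
Let $e_s=\frac1d\sum_{t\in N_B(s)}(f(t)-f(s))^2$, so that the sum of $e_s$ over either side of $B$ is $\cE(f)$. We bound each variance by the mean square distance from $f(s)$.

For the link of an arc $st$ with $s\in V^+$, this gives $\frac12e_s+e_t+(f(s)-f(t))^2$. By~\eqref{eq:weights}, these links contribute at most $\frac52\cE(f)$. For the link of an anchor $(s,i)$ it gives $\frac12e_s+\frac12\EE_{t\sim\nu_i(s)}(f(t)-f(s))^2$. By~\eqref{eq:weights} again, these links contribute at most $2\cE(f)$.
\end{proof}

\subsection{Choosing the tree}

\begin{prop}\label{prop:tree}
There is a family $\cT$ of vertex-disjoint connectors with the following properties, where $\Phi$ denotes the set of their slots.
\begin{enumerate}[label=(T\arabic*)]
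\item\label{T1} The pairs of hubs joined by the members of $\cT$ form a spanning tree on $[m]$.
\item\label{T2} If $H$ is $B$ or a hub and $t\in V(H)$, then $|N_H(t)\cap\Phi|\le\eps\deg_H(t)$.
\item\label{T3} For every slot $t$, the sum of $\nu_i(s)(t)$ over all anchors $(s,i)$ of $\cT$ is at most $\eps$.
\item\label{T4} $\sum_{\omega\in\cT}\sum_{\mu\in\omega}\Var_\mu f\le24\eps\,\cE(f)$ for all $f$.
\item\label{T5} $\sum_{s\in\Phi\cap V(H)}p_H(s)\Var_{\nu_H(s)}f\le12\eps\,\cE_H(f)$ for every hub $H$ and all $f$.
\end{enumerate}
\end{prop}
\begin{proof}
If $m=1$, take $\cT=\emptyset$. Otherwise, we make three successive choices.

\medskip\noindent\emph{Step 1: a spectrally thin family.} Let $b=10^5\ell$. With each connector $\omega$, joining $i$ and $i'$, we associate the quadratic forms in the table below. Each of them is represented as a matrix in a basis that is orthonormal for the corresponding reference form. Row 2 stands for one form for each hub $H$. In rows 0--2 we work modulo constant functions, so that the reference forms are positive definite.

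\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|l|c|c}
 & form of $\omega$ & reference form & bound on the trace\\ \hline
0 & $(g(i)-g(i'))^2$ & $\eps\cH(g)$ & $50\ell/(\eps\kappa)$\\
1 & $\sum_{\mu\in\omega}\Var_\mu(P_Bf)$ & $5\eps\,\cE(f)$ & $\ell/(\eps\kappa)$\\
2 & $\sum_{s\in\omega\cap V(H)}p_H(s)\Var_{\nu_H(s)}(P_Hf)$ & $2\eps\,\cE_H(f)$ & $4\ell/(\eps\theta^6d)$ in total\\
3 & $\sum_{v\in\omega}z(v)^2$ & $b\|z\|^2$ & $\ell/b$\\
4 & $\sum_{(s,k)\in\omega}\EE_{t\sim\nu_k(s)}z(t)^2$ & $b\|z\|^2$ & $2/b$
\end{tabular}
\end{center}

\noindent In row 3, $z$ is a function on $V$. In row 4, it is a function on the slots, and the sum is over the two anchors.

To check the traces, note that if the square of a linear functional is at most $r$ times the reference form, then its trace is at most $r$. Row 0 now follows from Lemma~\ref{lem:resist}. For rows 1 and 2, write $\Var_\mu h=\frac12\EE_{t,t'\sim\mu}(h(t)-h(t'))^2$ and use Lemma~\ref{lem:smooth}. In row 2 we also use that $\omega$ has at most $2\ell$ slots, each lying in at most $1/\theta$ hubs. Rows 3 and 4 are immediate. Since $C_0$ and $n$ are large, the traces add up to at most $10^{-4}$.

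Next, sum the forms over $\omega\in\Omega$ with coefficients $\eps w(\omega)$. In row 0 we obtain exactly the reference form. In every other row we obtain at most the reference form. For row 1, this follows from Lemmas~\ref{lem:links} and~\ref{lem:smooth}. For row 2, it follows from~\eqref{eq:weights}, Lemma~\ref{lem:smooth} and the inequality $\sum_sp_H(s)\Var_{\nu_H(s)}h\le2\cE_H(h)$. For rows 3 and 4, it follows from~\eqref{eq:weights}.

Apply Lemma~\ref{lem:select}, with $A_\omega$ given by row 0 and $A'_\omega$ by the direct sum of all the other forms. We obtain a multiset $\cS$ of connectors such that
\begin{equation}\label{eq:upper}
\text{in rows 1--4, the sum of the forms over $\cS$ is at most twice the reference form,}
\end{equation}
and in row 0 it is at least half of the reference form. Regard $\cS$ as a multigraph on $[m]$. Applying row 0 and Lemma~\ref{lem:resist} to indicator functions shows that this multigraph has edge-connectivity at least $\eps\kappa/(100\ell)$.

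\medskip\noindent\emph{Step 2: disjointness.} Let $\Gamma$ be the graph on $\cS$ in which two members are adjacent if they share a vertex. By row 3, every vertex lies in at most $2b$ members of $\cS$. So $\Gamma$ has maximum degree at most $\Delta=2b\ell$.

Let $k=4b/\eps$. Then $\Delta k=O(\ell^3)$. Since $\kappa=C_0\ell^4$, the multigraph $\cS$ is $4\Delta k$-edge-connected. By the theorem of Nash-Williams and Tutte, it has $2\Delta k$ edge-disjoint spanning trees. Hence the union of $k$ copies of its graphic matroid has $2\Delta$ disjoint bases. By Theorem~\ref{thm:ab}, there is a family $\cS'\subseteq\cS$ of pairwise vertex-disjoint connectors that is the union of $k$ edge-disjoint spanning trees.

\medskip\noindent\emph{Step 3: a random tree.} Let $\cT\subseteq\cS'$ be the random spanning tree from Theorem~\ref{thm:cvz}. It satisfies~\ref{T1}.

The ratio $|N_H(t)\cap\Phi|/\deg_H(t)$ and the sum in~\ref{T3} are both of the form $\sum_{\omega\in\cT}a_\omega$, with $0\le a_\omega\le\ell/(\theta d)$. For the former, $\sum_{\omega\in\cS'}a_\omega\le1$, because the connectors in $\cS'$ are disjoint. For the latter, $\sum_{\omega\in\cS'}a_\omega\le2b$ by row 4. So Theorem~\ref{thm:cvz} applies with $\mu=\eps/2$, and each bound fails with probability at most $\exp(-\eps\theta d/6\ell)$. There are $O(n^2)$ such bounds, so we can fix $\cT$ satisfying~\ref{T2} and~\ref{T3}.

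It remains to check~\ref{T4} and~\ref{T5}. For any distribution $\mu$,
\[
\Var_\mu f\le2\Var_\mu(P_Hf)+2\,\EE_\mu(f-P_Hf)^2 .
\]
By~\ref{T2} and~\ref{T3}, the links of $\cT$ put total mass at most $\eps$ on each slot. Using~\eqref{eq:upper} and Lemma~\ref{lem:smooth}, the left-hand side of~\ref{T4} is therefore at most
\[
2\cdot10\eps\,\cE(f)+2\eps\|f-P_Bf\|^2\le24\eps\,\cE(f).
\]
Similarly, \ref{T2} gives $\sum_{s\in\Phi\cap V(H)}p_H(s)\nu_H(s)(t)\le\eps p_H(t)$ for every $t\in V(H)$. So the left-hand side of~\ref{T5} is at most $2\cdot4\eps\,\cE_H(f)+2\cdot2\eps\,\cE_H(f)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Fix $\cT$ as in Proposition~\ref{prop:tree}. We call the arcs of its connectors \emph{forced}, and the slots outside $\Phi$ \emph{ordinary}. Every slot in $\Phi$ is either an end of a forced arc or an anchor. We call a slot \emph{free} if it is ordinary or an anchor. There are equally many free slots in $V^+$ and in $V^-$.

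Define a weighting $y$ of the edges of $B$ as follows.
\begin{itemize}
\item If both ends of $e$ are ordinary, then $y_e=1/d$.
\item If $(s,i)$ is an anchor, $t$ is ordinary and $e=st\in H_i$, then $y_e=1/\deg_i(s)$.
\item Otherwise, $y_e=0$.
\end{itemize}
By~\ref{T2} and~\ref{T3}, every ordinary slot has degree $1\pm\eps$ in $y$, and every anchor has degree in $[1-\eps,1]$.

\subsection{A fractional cycle factor}

We first remove the directed cycles from $R$. Let $R'$ be the set of edges of $R$ with two ordinary ends, and let $L=(\log n)^2$.

\begin{lem}\label{lem:acyclic}
There is a set $\tilde R\subseteq R'$, containing no directed cycle of $D$, with the following property. For every set $U$ of slots, if $F$ is the set of edges of $\partial U$ whose end in $V^+$ lies in $U$, then
\[
\Big|\frac{|F\cap\tilde R|}L-\frac{|F\cap R'|}d\Big|\le\eps\,x(\partial U).
\]
\end{lem}
\begin{proof}
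Select each edge of $R'$ independently with probability $L/d$. Take a maximal family of arc-disjoint directed cycles among the selected edges, and let $\tilde R$ consist of the selected edges outside these cycles. Then $\tilde R$ is acyclic.

Fix $U$ with $a=x(\partial U)>0$, so that $a\ge1/2$ and $|F|\le ad$. By Chernoff's bound, the number of selected edges in $F$ is within $\eps aL/2$ of its mean $|F\cap R'|L/d$, except with probability $e^{-\Omega(aL)}$.

Let $Z$ be the number of edges of $F$ in the removed cycles. By Lemma~\ref{lem:decomp}(b), an arc lies in at most $(\rho d)^{j-1}$ directed cycles of length $j$ in $R$. Summing over all families of arc-disjoint cycles $\gamma$ in $R$ that meet $F$, we obtain
\[
\EE\,e^Z\le\prod_\gamma\Big(1+(eL/d)^{|\gamma|}\Big)
\le\exp\Big(ad\sum_{j\ge2}(\rho d)^{j-1}(eL/d)^j\Big)\le e^a,
\]
where we used $\rho L^2=o(1)$. Hence $\PP(Z\ge\eps aL/2)=e^{-\Omega(aL)}$.

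By Karger's bound, there are $n^{O(a)}$ cuts of weight at most $a$. A union bound completes the proof.
\end{proof}

Obtain $\tilde y$ from $y$ by giving weight $1/L$ to the edges of $\tilde R$, and weight $0$ to all other edges of $R$. Applying Lemma~\ref{lem:acyclic} to $U$ and to its complement gives
\begin{equation}\label{eq:ytilde}
|\net_{\tilde y}(U)-\net_y(U)|\le2\eps\,x(\partial U),\qquad|\tilde y(\partial U)-y(\partial U)|\le2\eps\,x(\partial U).
\end{equation}

\begin{lem}\label{lem:fractional}
There is a stochastic weighting $x'$ on the free slots with $\frac12\tilde y\le x'\le\frac32\tilde y$.
\end{lem}
\begin{proof}
We verify the condition of Lemma~\ref{lem:flow} for $\tilde y$. Let $U$ be a set of free slots that minimises $\frac12\tilde y(\partial U)-\operatorname{def}(U)$. Extend it to a set $\hat U$ of slots such that no forced arc is cut, and such that $x(\partial\hat U)$ is as small as possible subject to this. Let $f$ be the indicator function of $\hat U$.

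Consider a link $\mu$ of $\cT$, arising from a forced arc $st$ or from an anchor $(s,i)$. Let $q_\mu$ be the $\mu$-measure of the set of slots where $f\ne f(s)$. We claim that $q_\mu\le5/6$.

For a forced arc, we have $q_\mu\le1/2$, since otherwise moving both of its ends would decrease $x(\partial\hat U)$. For an anchor, moving $s$ across the cut changes $\operatorname{def}(U)$ by at most $\eps$. So by the choice of $U$, the edges of $\partial U$ at $s$ have $\tilde y$-weight at most $1/2+\eps$. By~\ref{T2}, at most two thirds of the slots in $N_{H_i}(s)$ then have $f\ne f(s)$, which gives $q_\mu\le\frac12(1+\frac23)$. This proves the claim.

It follows that $q_\mu\le6q_\mu(1-q_\mu)=6\Var_\mu f$. The weightings $x$ and $y$ differ only on edges that touch $\Phi$. The total of $x_e+y_e$ over such edges $e\in\partial\hat U$ is at most $\sum_\mu2q_\mu$. Since $\cE(f)=x(\partial\hat U)$, property~\ref{T4} gives
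\begin{equation}\label{eq:thin}
\sum_{e\in\partial\hat U}|x_e-y_e|\le12\sum_\mu\Var_\mu f\le288\eps\,x(\partial\hat U).
\end{equation}

No forced arc is cut and $x$ is stochastic, so
\[
|U\cap V^+|-|U\cap V^-|=|\hat U\cap V^+|-|\hat U\cap V^-|=\net_x(\hat U).
\]
Also, $\tilde y$ vanishes at the ends of forced arcs. Therefore~\eqref{eq:ytilde} and~\eqref{eq:thin} give
\[
\operatorname{def}(U)=\net_x(\hat U)-\net_{\tilde y}(\hat U)\le290\eps\,x(\partial\hat U),
\qquad\tilde y(\partial U)\ge(1-290\eps)\,x(\partial\hat U).
\]
Hence $\operatorname{def}(U)\le\frac12\tilde y(\partial U)$, and by the choice of $U$ the same holds for all sets.
\end{proof}

\subsection{The hubs still expand}

Let $W_i$ be the restriction of $x'$ to the edges of $H_i$. Its vertex set consists of the set $O_i$ of ordinary slots of $H_i$, together with the slots $s$ for which $(s,i)$ is an anchor.

\begin{lem}\label{lem:stillexpand}
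Each $W_i$ is a $(\theta^7,2\theta^{999})$-expander.
\end{lem}
\begin{proof}
The weights are at most $2/(\theta d)=2\theta^{999}$. Every edge of $H_i$ between $V(W_i)$ and $O_i$ has weight at least $1/2d$. By~\ref{T2}, each vertex of $W_i$ has at least $\theta d/2$ neighbours in $O_i$. So all degrees lie in $[\theta/4,1]$.

By Cheeger's inequality, it now suffices to show that $W_i(\partial U)\ge\theta^3|U|/32$ for every $U\subseteq V(W_i)$ with $|U\cap O_i|\le|O_i|/2$. Put $U_0=U\cap O_i$.

Suppose first that $|U_0|<\theta|U|/8$. The anchors in $U$ send at least $\frac78|U|\cdot\frac{\theta d}2$ edges to $O_i$, and at most $d|U_0|$ of these end in $U_0$. So $W_i(\partial U)\ge\theta|U|/8$.

Now suppose that $|U_0|\ge\theta|U|/8$. Add slots of $\Phi\cap V(H_i)$ to $U_0$ so as to minimise the resulting cut of $H_i$, and let $f$ be the indicator function of the resulting set. For each $s\in\Phi\cap V(H_i)$, at most half of the edges at $s$ are cut, so the proportion of cut edges at $s$ is at most $2\Var_{\nu_i(s)}f$. By~\ref{T5}, at most a $24\eps$-fraction of the cut edges touch $\Phi$. By Lemma~\ref{lem:decomp}(a), there are therefore at least $\theta^2d|U_0|/2$ edges of $H_i$ between $U_0$ and $O_i\setminus U_0$. Hence $W_i(\partial U)\ge\theta^2|U_0|/4\ge\theta^3|U|/32$.
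\end{proof}

\subsection{Rounding and merging}

We build an auxiliary weighted graph. Its nodes are the free slots, together with two nodes $i^+,i^-$ for each hub $i$. It has the following edges:
\begin{itemize}
\item the edges of $\tilde R$, with their $x'$-weights;
\item an edge of weight $W_i(s)$ from $i^+$ to each $s\in V(W_i)\cap V^+$, and from $i^-$ to each $s\in V(W_i)\cap V^-$;
\item an edge $i^+i^-$, whose weight is $n$ minus the total weight of $W_i$.
\end{itemize}
This graph is bipartite. The slots have degree $1$, and the nodes $i^\pm$ have degree $n$.

Apply Lemma~\ref{lem:round}. Every free slot is then either matched along an edge of $\tilde R$ or assigned to one hub. Let $S_i^+\subseteq V^+$ and $S_i^-\subseteq V^-$ be the sets of slots assigned to hub $i$. Since $i^+$ and $i^-$ have the same degree, $|S_i^+|=|S_i^-|$. If $(s,i)$ is an anchor, then $s$ is necessarily assigned to hub $i$.

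By Lemmas~\ref{lem:stillexpand} and~\ref{lem:sample}(a), we can fix an outcome in which all the sets $S_i^\pm$ are $1$-typical in $W_i$. By Lemma~\ref{lem:sample}(b), for each $i$ there is then a stochastic $(\theta^8,\theta^{800})$-expander $X_i$ on $S_i^+\cup S_i^-$ whose edges lie in $H_i$.

Take a perfect matching in each $X_i$. Together with the chosen edges of $\tilde R$ and the forced arcs, these matchings form a perfect matching of $B$, that is, a cycle factor of $D$. Every cycle in it contains an arc of some hub. Indeed, $\tilde R$ is acyclic, and a cycle that contains a forced arc contains a whole connector, and hence an anchor.

We now process the hubs one by one. For hub $i$, delete the current matching between $S_i^+$ and $S_i^-$. The cycles that used it fall into $|S_i^+|$ paths, each starting at a slot of $S_i^-$ and ending at a slot of $S_i^+$. Index both the rows and the columns of $X_i$ by these paths, and apply Proposition~\ref{prop:hub}. This gives a new perfect matching of $X_i$ that joins all the paths into a single cycle. The other cycles do not change. Thus the partition of $V$ into cycles only becomes coarser.

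At the end, for each $i$, all the vertices with a slot in $S_i^+\cup S_i^-$ lie on one cycle, and every cycle arises in this way. Each connector of $\cT$ lies on a single cycle, and contains a slot assigned to each of the two hubs that it joins. By~\ref{T1}, all the hubs therefore give the same cycle. This is a Hamilton cycle of $D$. \qed

\section{Applications and tightness}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
If $d\ge n^\alpha$, then $\log_dn\le1/\alpha$. Also, $n\ge d-\lambda$, so a large gap forces $n$ to be large in terms of $\alpha$. Hence Theorem~\ref{thm:main} applies to the symmetric digraph associated with the graph. The same argument proves the statement for all regular digraphs.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
The adjacency matrix of an $r$-regular graph or digraph has norm $r$. In (i), the remaining graph is therefore an $(n,d-r,\lambda+r)$-graph with $d-r\ge d/2$, and Theorem~\ref{thm:poly} applies. The edge-disjoint cycles are found one at a time, each increasing $r$ by $2$. In (ii), the whole digraph $D$ satisfies $\lambda(D)\le\lambda(D_0)+d-d_0$, and so $d-\lambda(D)\ge C$.
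\end{proof}

\begin{prop}\label{prop:tight}
There is $c>0$ with the following property. If $d$ is a large multiple of $4$ and an $(n-d-2,d,d/2)$-graph exists, then there is an $(n,d,d-c)$-graph with a cut vertex.
\end{prop}
\begin{proof}
Let $G_1=K_{d+1}$, and let $G_2$ be the given graph. Delete a matching with $d/4$ edges from each of them, and join a new vertex $z$ to the $d$ ends of the deleted edges. The resulting graph $G$ is $d$-regular, and $z$ is a cut vertex. We have changed the adjacency matrix by a matching and a star, so all eigenvalues of $G$ are at least $-d/2-1-\sqrt d$.

Given $f\colon V(G)\to\mathbb R$, let $E=\sum_{uv\in E(G)}(f(u)-f(v))^2$, and let $a_j$ be the mean of $f$ on $V(G_j)$. After the deletion, each $G_j$ still has Laplacian gap at least $d/3$. So $\sum_{v\in V(G_j)}(f(v)-a_j)^2=O(E/d)$. Comparing $f(z)$ with its $d/2$ neighbours in $G_j$ then gives $(f(z)-a_j)^2=O(E/d)$. Since $G_1$ has only $d+1$ vertices, it follows that $\|f-a_2\|^2=O(E)$. Hence the second largest eigenvalue of $G$ is at most $d-c$.
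\end{proof}

\section{Concluding remarks}

For polynomial degree, we have determined up to a constant factor the spectral gap that forces a Hamilton cycle. For smaller degrees, the factor $(\log_dn)^4$ in Theorem~\ref{thm:main} comes only from the length of the connectors. The assumption $d\ge(\log n)^C$ is needed for the expander decomposition and for the concentration arguments. We believe that neither is necessary.

\begin{conj}
There is an absolute constant $C$ such that every $(n,d,\lambda)$-graph with $d-\lambda\ge C$ is Hamiltonian.
\end{conj}

It would also be interesting to find the best constant in Theorem~\ref{thm:poly}. We do not know whether, for large $d$, any fixed gap greater than $1$ suffices, as it does for perfect matchings and for $1$-toughness.

\end{document}
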